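\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\1{\mathds 1}
\newcommand\ii{\infty}
\newcommand\eps{\varepsilon}
\newcommand\gF{\mathfrak F}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\sS{\mathsf S}
\newcommand\bn{\mathbf n}
\newcommand\tr{\operatorname{Tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Op{\operatorname{Op}}
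\renewcommand\phi{\varphi}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\title{Ballistic large deviations in the Lieb-Liniger gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons on the line with a repulsive contact interaction, on the Euler scale, and we count the particles in half-lines at several successive times. We prove that the outcomes satisfy a large deviation principle with speed $N$, whose rate function is obtained by transporting the fluctuations of the initial state along the flow of generalized hydrodynamics. For piecewise constant generalized Gibbs states, the initial cost is the Yang-Yang free energy. This confirms the prediction of ballistic macroscopic fluctuation theory, at every coupling and for all macroscopic times. The proof relies on an exponential version of the phase space description of large fermionic systems due to Fournais, Lewin and Solovej, and on an exact formula for the effect of a spatial cut on the rapidities.
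\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Hydrodynamic equations tell us what a large system does with overwhelming probability. They say nothing about rare events, such as an atypical number of particles crossing a given point. When transport is ballistic, there is a simple conjecture for these events: they are caused by a rare initial profile, which then obeys the Euler equations, and their cost is the thermodynamic cost of that profile. For a quantum system the conjecture also asserts that counting the particles does not disturb their motion, even on events of exponentially small probability. We prove it here for the repulsive Lieb-Liniger gas.

\subsubsection*{The Lieb-Liniger Hamiltonian and its fermions}
We fix $c>0$ and consider, on the space $L^2_s(\R^N)$ of symmetric functions,
\begin{equation}
\boxed{H_N=-\frac{\hbar^2}2\sum_{j=1}^N\partial_{x_j}^2+\frac cN\sum_{j<k}\delta(x_j-x_k),\qquad \hbar=\frac1N,}
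\end{equation}
with time evolution $T_t=e^{-itH_N/\hbar}$. In the variables $Nx$ and $Nt$, this is the gas of~\cite{LL} with the fixed coupling $c$, observed on lengths and times of order $N$.

Let $\theta(\lambda)=2\arctan(\lambda/c)$ and $\phi=\theta'=2c/(c^2+\lambda^2)$. Note that $\int\phi=2\pi$. We write $p=-i\hbar\nabla$, we call $\cA$ the projection on the antisymmetric space $L^2_a(\R^n)$, and we define on $L^2(\R^n)$
\begin{equation}
Z_n=\sqrt{n!}\;\cA\,e^{-i\vartheta_n(p)},\qquad \vartheta_n(\lambda)=\frac12\sum_{1\leq j<k\leq n}\theta(\lambda_k-\lambda_j).
\end{equation}
With $C_n=\{x_1<\dots<x_n\}$, the expansion in Bethe eigenfunctions is the map
$$U\Psi=Z_n\big(\sqrt{n!}\,\1_{C_n}\Psi\big).$$
We use the following classical form of the completeness and orthogonality of these functions~\cite{Gaudin,HO,BCPS}: \emph{for every $n$, $U$ is unitary from $L^2_s(\R^n)$ onto $L^2_a(\R^n)$, and $UH_NU^*=\sum_jp_j^2/2$ for $n=N$.} The gas is thus equivalent to free fermions. Their momenta $\lambda_j$ are called \emph{rapidities}. Their positions $y_j$ are not those of the bosons, and all the difficulty lies in this difference.

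\subsubsection*{Generalized hydrodynamics and its fluctuations}
Generalized hydrodynamics~\cite{CDY,BCDF} describes the gas by a density $\rho(x,\lambda)$ of particles at $x$ with rapidity $\lambda$, which solves
\begin{equation}
\partial_t\rho+\partial_x(v\rho)=0,\qquad v=\lambda+\phi*(\rho v)-v\,\phi*\rho.
\label{eq:GHD}
\end{equation}
Convolutions with $\phi$ are always in the variable $\lambda$. We call $\rho$ \emph{admissible} if $\int\rho\leq1$ and
$$0\leq\rho\leq\rho_s:=\frac{1+\phi*\rho}{2\pi}.$$
For such a $\rho$ we put
$$Y_\rho(x,\lambda)=x+\frac12\iint\phi(\lambda-\lambda')\sgn(x-x')\rho(x',\lambda')\,dx'd\lambda'$$
and we call $\mu_\rho$ the image of $\rho$ under $(x,\lambda)\mapsto(Y_\rho(x,\lambda),\lambda)$. By Lemma~\ref{lem:curves} below, $\rho\mapsto\mu_\rho$ is a bijection from the admissible densities onto the densities of mass at most one satisfying the Pauli constraint
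\begin{equation}
\boxed{0\leq\mu(y,\lambda)\leq\frac1{2\pi}.}
\label{eq:Pauli}
\end{equation}
The hydrodynamic flow $\rho\mapsto\rho_t$ is then given by
\begin{equation}
\mu_{\rho_t}(y,\lambda)=\mu_\rho(y-t\lambda,\lambda).
\label{eq:flow}
\end{equation}
This solution of~\eqref{eq:GHD} comes from~\cite{DSY}. H\"ubner and Doyon~\cite{HD} proved, for a large class of data, that it is the unique solution of the integrated form of the equation. We take~\eqref{eq:flow} as the definition of the flow for all admissible data.

The conjecture recalled above is the \emph{ballistic macroscopic fluctuation theory} of Doyon, Perfetto, Sasamoto and Yoshimura~\cite{DPSY}, which extends the predictions of~\cite{DM,MBHD} for the statistics of currents. See also~\cite{KUSD}, where it is formulated through the map $\rho\mapsto\mu_\rho$. For non-interacting fermions, counting statistics are given by determinants and are well understood~\cite{LevLes,ABGK,JOPP}. For interacting quantum systems, large deviation principles are known in equilibrium, for instance for spin chains~\cite{Ogata} and for the total rapidity distribution of the Lieb-Liniger gas~\cite{DLP}. For the classical Toda lattice, the hydrodynamic limit and fluctuations were recently obtained in~\cite{AN1,AN2}, and equilibrium large deviations in~\cite{GGKL}. An exact transport equation for the quantum Calogero model appears in~\cite{BE}. Several routes from the Bethe ansatz to~\eqref{eq:GHD} are proposed in~\cite{DH}, where the control of the sum over permutations is identified as the missing step. To our knowledge, the conjecture has not been proved for any interacting quantum gas.

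\subsubsection*{Coherent states and counting statistics}
For $z=(z_1,\dots,z_n)$ with $z_j=(y_j,\lambda_j)\in\R^2$, let $f_z$ be the tensor product of the coherent states $(\pi\hbar)^{-1/4}e^{-(y-y_j)^2/2\hbar+i\lambda_jy/\hbar}$, and let
$$\mu_z=\frac1N\sum_{j=1}^n\delta_{z_j}.$$
Given a state (a density matrix) $\Gamma_N$ on $L^2_s(\R^N)$, we draw $z\in\R^{2N}$ with the Husimi density $(2\pi\hbar)^{-N}\langle f_z,U\Gamma_NU^*f_z\rangle$. We call the random measure $\mu_z$ the \emph{profile} of $\Gamma_N$.

Let $\cN_a=\sum_j\1(x_j<a)$ be the number of bosons to the left of $a$. We fix times $t_1\leq\dots\leq t_m$ and points $a_1,\dots,a_m$, and we measure $\cN_{a_i}$ at time $t_i$. The outcome $\bn=(n_1,\dots,n_m)$ has the probability $\tr(K_\bn\Gamma_NK_\bn^*)$, where
\begin{equation}
K_\bn=\1(\cN_{a_m}=n_m)\,T_{t_m-t_{m-1}}\cdots\1(\cN_{a_1}=n_1)\,T_{t_1}.
\end{equation}

\subsubsection*{Propagation of large deviations}
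Our first result holds for pure and mixed states alike. It requires no form of local equilibrium.

\begin{theorem}[Propagation of large deviations]\label{thm:dyn}
Assume that the profile of $\Gamma_N$ satisfies a large deviation principle with speed $N$ and good rate function $\cI$, in the space of probability measures on $\R^2$ with the weak topology. Then $\cI(\mu)=\ii$ unless $\mu=\mu_\rho$ for an admissible $\rho$, and $\bn/N$ satisfies a large deviation principle with speed $N$ and good rate function
\begin{equation}
\boxed{\mathcal J(u)=\inf\Big\{\cI(\mu_\rho)\ :\ \int_{-\ii}^{a_i}\!\int_\R\rho_{t_i}\,d\lambda\,dx=u_i,\quad i=1,\dots,m\Big\}.}
\end{equation}
\end{theorem}

In particular, a history which does not come from the hydrodynamic flow has a probability smaller than any exponential in $N$.

\subsubsection*{Local equilibrium states}
We now compute $\cI$ for a gas prepared in boxes $I_\ell=(b_{\ell-1},b_\ell)$, with $b_0<\dots<b_L$, each in its own generalized Gibbs state. Let $w_1,\dots,w_L$ be continuous functions with $w_\ell(\lambda)\geq|\lambda|/C-C$. We identify the wave functions having $n_\ell$ particles in $I_\ell$ with $\bigotimes_\ell L^2_s(I_\ell^{n_\ell})$, and we set
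\begin{equation}
\Gamma_N=\frac1{\mathcal Z_N}\bigoplus_{n_1+\dots+n_L=N}\ \bigotimes_{\ell=1}^L\ \1_{I_\ell^{n_\ell}}\,U^*e^{-\sum_{j=1}^{n_\ell}w_\ell(p_j)}U\,\1_{I_\ell^{n_\ell}}.
\label{eq:GGE}
\end{equation}
For $w_\ell=\beta_\ell\lambda^2/2-\alpha_\ell$, each factor is the thermal density matrix of the line restricted to the box. Let $w(x,\lambda)=w_\ell(\lambda)$ for $x\in I_\ell$ and $s(n)=-n\log n-(1-n)\log(1-n)$. The Yang-Yang free energy~\cite{YY} is
\begin{equation}
\cF(\mu_\rho)=\iint\Big(w\rho-\rho_s\,s(\rho/\rho_s)\Big)\,dx\,d\lambda
\end{equation}
when $\rho$ is admissible, has mass one and is supported in $[b_0,b_L]\times\R$. We set $\cF=+\ii$ on all other measures.

\begin{theorem}[Large deviations in local equilibrium]\label{thm:eq}
We have $N^{-1}\log\mathcal Z_N\to-\min\cF$. The profile of the state~\eqref{eq:GGE} satisfies a large deviation principle with speed $N$ and good rate function
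\begin{equation}
\boxed{\cI=\cF-\min\cF.}
\end{equation}
\end{theorem}

\begin{example}[Full counting statistics of the current]
Start from~\eqref{eq:GGE} and measure $\cN_a$ at the times $0$ and $t$. The difference $Q=n_1-n_2$ is the net number of particles which have crossed $a$ to the right. The two theorems and Varadhan's lemma give, for all $\xi\in\R$,
$$\lim_{N\to\ii}\frac1N\log\mathbb E\,e^{\xi Q}=\sup_\rho\Big\{\xi\int_{-\ii}^a\!\int_\R(\rho-\rho_t)\,d\lambda\,dx-\cF(\mu_\rho)\Big\}+\min\cF.$$
This is the variational formula predicted in~\cite{DPSY}. The case $L=2$ is the partitioning protocol, with two reservoirs of macroscopic size.
\end{example}

\subsubsection*{Discussion and strategy of proof}
Our starting point is the idea of Fournais, Lewin and Solovej~\cite{FLS}. They showed that an \emph{arbitrary} sequence of $N$-fermion states, with $\hbar=N^{-1/d}$, behaves as a statistical mixture of phase space densities which retain from quantum mechanics only the bound~\eqref{eq:Pauli}. They combined this with localization in Fock space~\cite{Lewin} to study ground states. We apply the same two tools to the fermions $U\Psi$, at the exponential scale. The constant in~\eqref{eq:Pauli} is essential: since $\int\phi=2\pi$, it is exactly the threshold at which our argument recovers the position $x$ from the profile. At the exponential scale, the $N!$ terms of the Bethe wave function are harmless, because semi-classical tails are of order $e^{-\delta N^{3/2}}$.

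The main difficulty is that a measurement might change the rapidities of a positive fraction of the particles, with a probability which is only exponentially small. Bounds on commutators cannot exclude this. For spin chains one would use Araki's estimates~\cite{Araki,Ogata}, but here the local density is unbounded. Our substitute is the exact formula~\eqref{eq:exact}. It shows that conjugating a cut by an exponential of suitable conserved charges only affects the particles at a microscopic distance from the cut.

Several ingredients have a history. The product of Section~\ref{sec:Bethe} is that of the Zamolodchikov-Faddeev algebra, and Lemma~\ref{lem:support} is a relative of the ordering theorem of~\cite{CTW} and of wedge locality~\cite{Lechner}. Charges of finite range were considered in~\cite{EMP}. The classical relation between $x_j$ and $y_j$ is from~\cite{DH}, and the fixed point equation~\eqref{eq:curve} is that of~\cite{HD}.

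We do not treat an external potential during the evolution. Theorem~\ref{thm:eq} concerns the states~\eqref{eq:GGE}, and we do not prove its analogue for Gibbs states with hard walls or in a smooth trap.

\subsubsection*{Organization of the paper}
Section~\ref{sec:Bethe} contains the exact identities. In Section~\ref{sec:measures} we study fermionic phase space measures at the exponential scale. Theorems~\ref{thm:dyn} and~\ref{thm:eq} are proved in Sections~\ref{sec:dyn} and~\ref{sec:eq}. Constants $C$ never depend on $N$ or on the number $n\leq N$ of particles.

\section{Localization and the Bethe transform}\label{sec:Bethe}

From now on we work in $\gF=\bigoplus_{n=0}^NL^2_a(\R^n)$, and we transport $T_t$ and $\cN_a$ to this space using $U$. Tensor powers of $\gF$ are always restricted to at most $N$ particles in total.

\subsection{The product of two states}
Let $\vartheta_{n,n'}(\lambda)=\frac12\sum_{j\leq n<k\leq n+n'}\theta(\lambda_k-\lambda_j)$. For $\Phi\in L^2_a(\R^n)$ and $\Phi'\in L^2_a(\R^{n'})$ we define
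\begin{equation}
\Phi\star\Phi'=\sS(\Phi\otimes\Phi'):=\binom{n+n'}{n}^{1/2}\cA\,e^{-i\vartheta_{n,n'}(p)}\,\Phi\otimes\Phi'.
\label{eq:product}
\end{equation}
Since $\vartheta_{n,n'}$ is symmetric in each group of variables, we have
\begin{equation}
Z_{n+n'}(u\otimes u')=Z_nu\star Z_{n'}u'
\label{eq:ZZ}
\end{equation}
for all $u,u'$. In particular the product is associative.

For an interval $I$, let $\gF_I=\bigoplus_nZ_nL^2(C_n\cap I^n)$ be the space of states whose bosons are all in $I$, and let $P_I$ be the projection on it. If $I$ and $I'$ are adjacent and $I$ is on the left, then by~\eqref{eq:ZZ} and the unitarity of $U$ the map $\sS$ is unitary from $\gF_I\otimes\gF_{I'}$ onto $\gF_{I\cup I'}$. It is the usual factorization of the bosonic Fock space.

\begin{lemma}[Supports]\label{lem:support}
We have $Z_nL^2(I^n)\subset\gF_I$. Consequently $\gF_I\star\gF_I\subset\gF_I$.
\end{lemma}

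\begin{proof}
Let $u\in L^2(I^n)$ and let $v\in L^2(C_n)$ vanish on $I^n$. We must show that $\langle Z_nv,Z_nu\rangle=0$. The expression $\sum_{j<k}\theta(\lambda_k-\lambda_j)\sgn(x_k-x_j)$ is invariant under simultaneous permutations of $x$ and $\lambda$. Hence
$$\langle Z_nv,Z_nu\rangle=\sum_\sigma\sgn(\sigma)\Big\langle\sigma v,\prod_{(j,k)\in{\rm Inv}_\sigma}e^{-i\theta(p_k-p_j)}\,u\Big\rangle,$$
where ${\rm Inv}_\sigma$ is the set of pairs $j<k$ such that $x'_k<x'_j$ for $x'$ in the chamber $\sigma C_n$, which supports $\sigma v$. Because $c>0$,
$$e^{-i\theta(q)}=-1+2c\int_0^\ii e^{-c\tau}e^{-i\tau q}\,d\tau.$$
The product is therefore a superposition of translations which send $x$ to $x'=x+\sum_{{\rm Inv}_\sigma}\tau_{jk}(e_k-e_j)$, with $\tau_{jk}\geq0$.

Assume that $x'\in\sigma C_n$ and that all the $x_j$ are less than $b$. Let $G=\{j:x'_j\geq b\}$. If $(j,k)\in{\rm Inv}_\sigma$ and $k\in G$, then $j\in G$. Thus $\sum_{j\in G}x'_j\leq\sum_{j\in G}x_j$, which forces $G=\emptyset$. The same argument applies to a lower bound. So $x\in I^n$ implies $x'\in I^n$, and every term vanishes. The second statement follows from~\eqref{eq:ZZ}.
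\end{proof}

\subsection{Conjugation of a cut}
Let $\gamma(\lambda)=\int_{[-S,S]}e^{-i\tau\lambda}\,d\hat\gamma(\tau)$, where $\hat\gamma$ is a finite measure. We assume that $\gamma$ is real with $\inf\gamma>0$, and we put
$$\kappa=\frac{\sup\gamma}{\inf\gamma},\qquad E=\prod_j\gamma(p_j)^{-1}\quad\text{on }\gF.$$

\begin{lemma}[Conjugation of a cut]\label{lem:conj}
Let $P$ be $P_{(-\ii,a)}$ or $P_{(a,\ii)}$, and let $Q_r$ project on the states having exactly $r$ bosons in $[a-\hbar S,a+\hbar S]$. Then
$$\|EPE^{-1}Q_r\|\leq\binom Nr^{1/2}\kappa^r.$$
\end{lemma}

\begin{proof}
We treat $P=P_{(-\ii,a)}$, the other case being symmetric. Every state is a sum of products of an element of $\gF_{(-\ii,a)}$ and an element of $\gF_{(a,\ii)}$. Decomposing $\Phi$ in this way and using Lemma~\ref{lem:support}, we find for every $\Phi\in\gF$
\begin{equation}
P(\Phi_-\star\Phi)=\Phi_-\star P\Phi,\qquad P(\Phi\star\Phi_+)=0,
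\label{eq:module}
\end{equation}
when $\Phi_-\in\gF_{(-\ii,a)}$, and when $\Phi_+\in\gF_{(a,\ii)}$ has at least one particle.

Next, $E^{\pm1}$ is multiplicative for $\star$. Moreover $E^{-1}Z_nu=Z_n\prod_j\gamma(p_j)u$, and $\gamma(p)$ enlarges supports by at most $\hbar S$. By Lemma~\ref{lem:support}, $E^{-1}$ maps $\gF_{(-\ii,a-\hbar S)}$ into $\gF_{(-\ii,a)}$, and $\gF_{(a+\hbar S,\ii)}$ into $\gF_{(a,\ii)}$.

The range of $Q_r$ is spanned by the products $\Phi_-\star\Phi_0\star\Phi_+$ associated with the three intervals delimited by $a\pm\hbar S$, where $\Phi_0$ has $r$ particles. By~\eqref{eq:module}, $EPE^{-1}$ annihilates such a product unless $\Phi_+$ is the vacuum, in which case
\begin{equation}
EPE^{-1}(\Phi_-\star\Phi_0)=\Phi_-\star(EPE^{-1}\Phi_0).
\label{eq:exact}
\end{equation}
The product on the left is isometric, the one on the right has norm at most $\binom Nr^{1/2}$ by~\eqref{eq:product}, and $\|EPE^{-1}\|\leq\kappa^r$ on $r$-particle states.
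\end{proof}

\section{Fermionic measures at the exponential scale}\label{sec:measures}

\subsection{Definitions and main statement}
Let $\cK$ and $\cK'$ be the compact spaces of positive measures of mass at most one on $[-\ii,\ii]^2$ and on $[-\ii,\ii]$, respectively. We use the bounded Lipschitz distance in the variables $\arctan y$ and $\arctan\lambda$, so that ${\rm dist}(\mu_z,\mu_{z'})\leq|z-z'|_1/N$. The $\lambda$-marginal of $\mu\in\cK$ is denoted by $\bar\mu\in\cK'$. A measure is \emph{tight} if it has no mass at infinity.

The map $\cT\Phi(z)=\langle f_z,\Phi\rangle$ is an isometry into $L^2(\R^{2n},(2\pi\hbar)^{-n}dz)$. We consider two operator-valued probability measures on $\gF$,
$$M(\cO)=\cT^*\1(\mu_z\in\cO)\cT,\qquad R(\cV)=\1\Big(\frac1N\sum_j\delta_{p_j}\in\cV\Big),$$
for $\cO\subset\cK$ and $\cV\subset\cK'$. On tensor powers of $\gF$ we use their products.

Let $A$ be, for each $N$, a family of operators of norm at most $e^{CN}$ between two such spaces, equipped with measures $M_1$ and $M_2$. We say that $A$ \emph{separates} $k$ from $k'$ if, for every $\omega>0$, there are neighborhoods $\cO$ of $k$ and $\cO'$ of $k'$ such that
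$$\|M_2(\cO')^{1/2}AM_1(\cO)^{1/2}\|\leq e^{-\omega N}$$
for large $N$, uniformly in the family. Otherwise we write $k\xrightarrow{A}k'$. The letter $\mu$ always refers to the measure $M$, and the letter $\nu$ to $R$.

\begin{lemma}[Rules of calculus]\label{lem:rules}
\begin{itemize}
\item[(a)] $k\xrightarrow{A}k'$ if and only if $k'\xrightarrow{A^*}k$. A relation for $A\otimes B$ implies the corresponding relations for $A$ and for $B$.
\item[(b)] If $k\xrightarrow{AB}k''$, then $k\xrightarrow{B}k'\xrightarrow{A}k''$ for some $k'$. Either measure may be used on the intermediate space.
\item[(c)] If $A$ separates $k$ from every point of a closed set $\mathcal C$, then for every $\omega$ there is a neighborhood $\cO$ of $k$ with $\|M_2(\mathcal C)^{1/2}AM_1(\cO)^{1/2}\|\leq e^{-\omega N}$ for large $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), suppose that there is no such $k'$ and fix $\omega$. Each $k'$ has a neighborhood on which one of the two relevant norms is at most $e^{-\omega N}$. By compactness there is a finite Borel partition $(\cO_i)$ subordinate to these neighborhoods. Writing $AB=\sum_iAM(\cO_i)B$, and intersecting the neighborhoods of $k$ and those of $k''$, we obtain the bound $e^{(C-\omega)N}$. Part (c) follows from the same covering argument.
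\end{proof}

For $\mu_1,\mu_2\in\cK$ with tight $\lambda$-marginals, we define $\mu_1\star\mu_2$ as the sum of the images of $\mu_1$ and $\mu_2$ under the respective shears
$$y\mapsto y-\tfrac12\phi*\bar\mu_2(\lambda),\qquad y\mapsto y+\tfrac12\phi*\bar\mu_1(\lambda).$$
The following is the main result of the section. Its first part is the exponential form of the bound on the limiting measures in~\cite[Sec.~2]{FLS}.

\begin{theorem}[Semi-classical relations]\label{thm:sc}
\begin{itemize}
\item[(i)] If the restriction of $\mu$ to $\R^2$ does not satisfy~\eqref{eq:Pauli}, then $\mu$ has a neighborhood $\cO$ with $N^{-1}\log\|M(\cO)\|\to-\ii$. Such a $\mu$ occurs in no relation.
\item[(ii)] If $\mu\xrightarrow{1}\nu$, then $\nu=\bar\mu$.
\item[(iii)] If $\mu\xrightarrow{T_t}\mu'$ and $\mu$ is tight, then $\mu'$ is the image of $\mu$ under $(y,\lambda)\mapsto(y+t\lambda,\lambda)$.
\item[(iv)] If $(\mu_1,\mu_2)\xrightarrow{\sS}\mu$, then $\bar\mu=\bar\mu_1+\bar\mu_2$. If $\bar\mu$ is tight, then $\mu=\mu_1\star\mu_2$.
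\item[(v)] If $k\xrightarrow{P_{(-\ii,a)}}\mu$ and $\bar\mu$ is tight, then $y\leq a+\frac12\phi*\bar\mu(\lambda)$ holds $\mu$-a.e. For $P_{(a,\ii)}$ we have $y\geq a-\frac12\phi*\bar\mu(\lambda)$ instead.
\end{itemize}
\end{theorem}

\subsection{Two estimates}
For a function $h$ on $\R^2$, let $\Op(h)=(2\pi\hbar)^{-1}\int h(z)|f_z\rangle\langle f_z|\,dz$. If $0\leq h\in L^1$, then Jensen's inequality in each coherent state (the Berezin-Lieb inequality) gives
\begin{equation}
\log\det\big(1+\Op(h)\big)\leq\frac N{2\pi}\int\log(1+h*G_\hbar)=\frac N{2\pi}\int\log(1+h)+o(N),
\label{eq:BL}
\end{equation}
where $G_\hbar$ is the centered Gaussian density of variance $\hbar$ on $\R^2$.

\begin{lemma}[Propagation of coherent states]\label{lem:kernel}
Let $\vartheta$ be one of $\pm\vartheta_n$, $\vartheta_{n,n'}$, $t|\lambda|^2/2\hbar$ or $0$, and let $\chi_\vartheta(y,\lambda)=(y+\hbar\nabla\vartheta(\lambda),\lambda)$. For large $N$,
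\begin{equation}
|\langle f_{z'},e^{-i\vartheta(p)}f_z\rangle|\leq C^N\exp\big(-\sqrt N\,|z'-\chi_\vartheta(z)|_1\big).
\label{eq:kernel}
\end{equation}
The part of the kernel of $\cT e^{-i\vartheta(p)}\cT^*$ where $|z'-\chi_\vartheta(z)|_1\geq\delta N$ has operator norm at most $C^Ne^{-\delta N^{3/2}/2}$.
\end{lemma}

\begin{proof}
Up to a phase, the scalar product in dimension $n$ equals
$$(\pi\hbar)^{-n/2}\int_{\R^n}\exp\Big(-\frac{|q-\lambda|^2+|q-\lambda'|^2}{2\hbar}+\frac i\hbar(y'-y)\cdot q-i\vartheta(q)\Big)\,dq.$$
We shift $q$ to $q+i\sqrt\hbar\,e$, where $e\in\{\pm1\}^n$ consists of the signs of $y'-y-\hbar\nabla\vartheta(\lambda)$. Since $\theta$ is analytic with bounded derivatives in the strip $|{\rm Im}\,\lambda|\leq c/2$, we have
$${\rm Im}\,\vartheta(q+i\sqrt\hbar\,e)=\sqrt\hbar\,e\cdot\nabla\vartheta(q)+O(N),\qquad \hbar|\nabla\vartheta(q)-\nabla\vartheta(\lambda)|_1\leq C|q-\lambda|_1.$$
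The modulus of the integrand is thus at most
$$C^N\exp\Big(-\frac{|y'-y-\hbar\nabla\vartheta(\lambda)|_1-C|q-\lambda|_1}{\sqrt\hbar}-\frac{|q-\lambda|^2+|q-\lambda'|^2}{2\hbar}\Big).$$
Using $|\lambda-\lambda'|_1\leq|q-\lambda|_1+|q-\lambda'|_1$ and integrating in $q$, we get~\eqref{eq:kernel}. The last statement is Schur's test, since $\chi_\vartheta$ preserves the volume and $(2\pi\hbar)^{-n}\int e^{-\sqrt N|z|_1/2}dz\leq C^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sc}}
(i) Choose $0\leq g\in C_c(\R^2)$ and $\delta>0$ such that $\cO=\{\mu':\int g\,d\mu'>\frac1{2\pi}\int g+\delta\}$ contains $\mu$. For $\tau>0$ we have, on $n$-particle states,
$$M(\cO)\leq e^{-\tau N(\frac1{2\pi}\int g+\delta)}\Op(e^{\tau g})^{\otimes n}.$$
Since $\Op(e^{\tau g})\geq1$, the norm of its tensor power on \emph{antisymmetric} functions is at most its determinant. By~\eqref{eq:BL}, $\|M(\cO)\|\leq e^{-\tau\delta N+o(N)}$, and $\tau$ is arbitrary.

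(ii) The $\lambda$-marginal of $|\cT\Phi|^2$ is the momentum density of $\Phi$, convolved with the law of a vector $\xi$ of independent Gaussians of variance $\hbar/2$. It suffices to note that
\begin{equation}
\mathbb P(|\xi|_1\geq\delta N)\leq C^Ne^{-\delta N^{3/2}}.
\label{eq:Gauss}
\end{equation}

(iii) and (iv) We apply Lemma~\ref{lem:kernel}. For (iv), the projection $\cA$ commutes with $\1(\mu_z\in\cO)$ and the binomial factor in~\eqref{eq:product} is at most $2^N$. The map $\chi_{\vartheta_{n,n'}}$ leaves the rapidities unchanged, and it sends a pair of configurations with empirical measures $\mu_1,\mu_2$ to one with empirical measure $\mu_1\star\mu_2$. If $\nu_j\to\nu$ in $\cK'$ and $\nu$ is tight, then $\phi*\nu_j\to\phi*\nu$ uniformly. Hence the maps in (iii) and (iv) are continuous at the points considered, and the claims follow.

(v) Let $u$ be normalized and supported in $(-\ii,a)^n$. The $y$-marginal of $|\cT u|^2$ is $|u|^2$ convolved with the law of $\xi$. By~\eqref{eq:Gauss}, $\cT u$ lives on the set where $\sum_j(y_j-a)_+\leq\delta N$, up to an error of norm $C^Ne^{-\delta N^{3/2}/2}$. We have $|\hbar\partial_j\vartheta_n|\leq\frac12\phi*\bar\mu_z(\lambda_j)$. So by Lemma~\ref{lem:kernel}, $\cT e^{-i\vartheta_n(p)}u$ lives, up to a similar error, on the symmetric set
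$$\sum_j\Big(y_j-a-\tfrac12\phi*\bar\mu_z(\lambda_j)\Big)_+\leq C\delta N.$$
The same holds for $\cT Z_nu$, because $\sqrt{N!}\,C^Ne^{-\delta N^{3/2}/2}$ is smaller than any exponential. If $\mu$ violates the conclusion and $\delta$ is small, then $\mu$ has a neighborhood containing no $\mu_z$ with $z$ in this set. The other half-line is symmetric.\qed

\section{Propagation: proof of Theorem~\ref{thm:dyn}}\label{sec:dyn}

\subsection{Counting is determined by the profile}
Let $\cB$ be the set of $\mu\in\cK$ such that $\bar\mu$ is tight and the restriction of $\mu$ to $\R^2$ satisfies~\eqref{eq:Pauli}. Mass at $y=\pm\ii$ is allowed. The next lemma, proved in Appendix~\ref{app}, describes the curve in phase space which corresponds to the point $x=a$.

\begin{lemma}[Cutting curves]\label{lem:curves}
For $\mu\in\cB$ and $a\in\R$, the equation
\begin{equation}
Y(\lambda)=a+\frac12\int\phi(\lambda-\lambda')\sgn\big(Y(\lambda')-y'\big)\,d\mu(y',\lambda')
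\label{eq:curve}
\end{equation}
has a unique continuous solution $Y_a$. Let $\nu_a^-(\mu)$ and $\nu_a^+(\mu)$ be the $\lambda$-marginals of the parts of $\mu$ where $y<Y_a(\lambda)$ and $y>Y_a(\lambda)$. They are continuous functions of $(a,\mu)\in\R\times\cB$, and $\mu$ is determined by $\bar\mu$ and $(\nu_a^-(\mu))_{a\in\R}$.

The map $\rho\mapsto\mu_\rho$ is a bijection from the admissible densities onto the tight elements of $\cB$. We have $\nu_a^-(\mu_\rho)=\int_{-\ii}^a\rho\,dx$ and $2\pi\mu_\rho(Y_\rho,\lambda)=\rho/\rho_s$.
\end{lemma}

We write $h_a(\mu)$ for the mass of $\nu_a^-(\mu)$. With $P_-=P_{(-\ii,a)}$ and $P_+=P_{(a,\ii)}$, the localization at $a$ is the isometry
$$J_a=(P_-\otimes P_+)\sS^*:\gF\to\gF\otimes\gF.$$
It transforms $\cN_a$ into the number of particles in the first factor.

Assume that $\mu\xrightarrow{J_a}(\nu_1,\nu_2)$. Applying Lemma~\ref{lem:rules} to $J_a^*$, we find $\mu_1,\mu_2$ with
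\begin{equation}
\nu_1\xrightarrow{P_-}\mu_1,\qquad\nu_2\xrightarrow{P_+}\mu_2,\qquad(\mu_1,\mu_2)\xrightarrow{\sS}\mu.
\label{eq:chain}
\end{equation}
If $\bar\mu$ is tight, then Theorem~\ref{thm:sc} shows that $\mu\in\cB$ and $\mu=\mu_1\star\mu_2$. By part (v), the sheared $\mu_1$ lies below the curve $Y=a+\frac12\phi*(\bar\mu_1-\bar\mu_2)$ and the sheared $\mu_2$ lies above it. The curve is $\mu$-negligible, so $Y$ solves~\eqref{eq:curve}. By uniqueness,
\begin{equation}
\bar\mu_1=\nu_a^-(\mu),\qquad\bar\mu_2=\nu_a^+(\mu).
\label{eq:split}
\end{equation}
Since $P_-$ preserves the number of particles, $\nu_1$ has the mass $h_a(\mu)$. We have proved the following.

\begin{proposition}[Counting]\label{prop:count}
For $\mu\in\cB$ and $\delta>0$, the projection $\1(|\cN_a/N-h_a(\mu)|\geq\delta)$ separates $\mu$ from every point.
\end{proposition}

\subsection{Counting does not change the profile}

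\begin{proposition}[A cut preserves the rapidities]\label{prop:cut}
Let $P=P_\pm$. If $\nu\xrightarrow{P}\nu'$ and one of the two measures is tight, then $\nu=\nu'$.
\end{proposition}

\begin{proof}
Since $P=P^*$, we may assume that $\nu$ is tight.

We first claim that, for fixed $S$ and $\delta>0$, the projection $Q=\sum_{r>\delta N}Q_r$ of Lemma~\ref{lem:conj} separates $\nu$ from every point. By Lemma~\ref{lem:rules}(b) and Theorem~\ref{thm:sc}(i)--(ii), it suffices to show that it separates every $\mu\in\cB$ from every point. Choose $\eps>0$ with $h_{a+\eps}(\mu)-h_{a-\eps}(\mu)<\delta/3$. For large $N$,
$$Q\leq\sum_\pm\1\big(|\cN_{a\pm\eps}/N-h_{a\pm\eps}(\mu)|\geq\delta/3\big),$$
and the claim follows from Proposition~\ref{prop:count}.

Now let $\nu'\neq\nu$. If the masses differ, the two points are separated by conservation of the particle number. Otherwise there is $g\in C_c(\R)$ with $\int g\,d\nu'-\int g\,d\nu=5$. Fix $\omega>0$. The function $e^{-\omega g}-1$ is a uniform limit of real Schwartz functions with compactly supported Fourier transforms. Hence there is a $\gamma$ as in Lemma~\ref{lem:conj} with $|\log\gamma+\omega g|\leq1$. Let $\cV$ and $\cV'$ be neighborhoods of $\nu$ and $\nu'$ on which the integral of $g$ varies by at most $1$. As $E$ commutes with $R$,
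\begin{align*}
\|R(\cV')PR(\cV)\|&\leq\|R(\cV')E^{-1}\|\;\|EPE^{-1}R(\cV)\|\;\|ER(\cV)\|\\
&\leq e^{(2-3\omega)N}\Big(\sum_{r\leq\delta N}\binom Nr^{1/2}\kappa^r+\kappa^N\|QR(\cV)\|\Big).
\end{align*}
We choose $\delta$ so small that the sum is at most $e^N$ for large $N$. By the claim and Lemma~\ref{lem:rules}(c), we can then shrink $\cV$ so that the last term is at most $1$. Since $\omega$ is arbitrary, $P$ separates $\nu$ from $\nu'$.
\end{proof}

\begin{corollary}[Local rapidities]\label{cor:local}
Assume that $\mu\xrightarrow{J_a}(\nu_1,\nu_2)$, and that $\bar\mu$ or $\nu_1+\nu_2$ is tight. Then $\mu\in\cB$, $\nu_1=\nu_a^-(\mu)$ and $\nu_2=\nu_a^+(\mu)$.
\end{corollary}

\begin{proof}
In~\eqref{eq:chain} we have $\nu_1\xrightarrow{P_-}\bar\mu_1$ and $\nu_2\xrightarrow{P_+}\bar\mu_2$, by Lemma~\ref{lem:rules}(b) and Theorem~\ref{thm:sc}(ii). We also have $\bar\mu=\bar\mu_1+\bar\mu_2$. Under either assumption, Proposition~\ref{prop:cut} gives $\nu_i=\bar\mu_i$, and $\bar\mu$ is tight. We conclude with~\eqref{eq:split}.
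\end{proof}

\begin{proposition}[Absence of back-action]\label{prop:back}
Let $X$ be the family of all functions of $\cN_a$ and of the total particle number which are bounded by $1$. If $\mu\xrightarrow{X}\mu'$ and $\bar\mu$ is tight, then $\mu'=\mu$.
\end{proposition}

\begin{proof}
We have $X=J_a^*X'J_a$, where $X'$ commutes with the projections $R\otimes R$. So $J_a$ relates both $\mu$ and $\mu'$ to the same pair $(\nu_1,\nu_2)$. Corollary~\ref{cor:local}, applied first to $\mu$ and then to $\mu'$, shows that $\mu,\mu'\in\cB$ and $\bar\mu'=\nu_1+\nu_2=\bar\mu$.

Let $b<a$. Then $X=J_b^*X''J_b$, where $X''$ depends on the first factor only through its number of particles. Hence $X''$ commutes with $R\otimes1$, and Corollary~\ref{cor:local} gives $\nu_b^-(\mu)=\nu_b^-(\mu')$. For $b>a$ we obtain in the same way $\nu_b^+(\mu)=\nu_b^+(\mu')$. Thus $\nu_b^-(\mu)=\nu_b^-(\mu')$ for all $b\neq a$, and for $b=a$ by continuity. Lemma~\ref{lem:curves} gives $\mu=\mu'$.
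\end{proof}

\subsection{End of the proof}
We write $\Gamma=U\Gamma_NU^*$, so that the law of the profile is $\tr\Gamma M(\cdot)$. By the contraction principle, the large deviation principle also holds in $\cK$, with $\cI=\ii$ on the measures which are not tight or not of mass one. By Theorem~\ref{thm:sc}(i) and Lemma~\ref{lem:curves}, $\cI$ is finite only at measures $\mu_\rho$. On these we define
$$\mathbf h(\mu_\rho)=\big(h_{a_i}(\mu_{\rho_{t_i}})\big)_{i=1}^m.$$
This map is continuous, hence $\mathcal J$ is a good rate function.

Let $\mu=\mu_\rho$ and $\delta>0$. We follow $\mu$ through the factors of $K_\bn$, using Lemma~\ref{lem:rules}(b). Each evolution acts by~\eqref{eq:flow}, by Theorem~\ref{thm:sc}(iii). Each projection leaves the profile unchanged, by Proposition~\ref{prop:back}. By Proposition~\ref{prop:count}, a projection with a wrong outcome allows no relation at all. Lemma~\ref{lem:rules}(c) then provides, for every $\omega$, a neighborhood $\cO$ of $\mu$ such that for large $N$
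\begin{equation}
\|K_\bn M(\cO)^{1/2}\|\leq e^{-\omega N}\qquad\text{whenever}\quad|\bn/N-\mathbf h(\mu)|\geq\delta.
\label{eq:main}
\end{equation}
This estimate does not involve the state.

\emph{Upper bound.} Let $\mathcal C\subset[0,1]^m$ be closed and let $0\leq\omega<\inf_{\mathcal C}\mathcal J$. If $\cI(\mu)>\omega$, then $\mu$ has a neighborhood of probability at most $e^{-\omega N}$. Otherwise $\mathbf h(\mu)\notin\mathcal C$, and $\mu$ has a neighborhood on which~\eqref{eq:main} holds for all $\bn/N\in\mathcal C$. Take a finite partition $(\cO_i)$ of $\cK$ subordinate to these neighborhoods. In the Hilbert-Schmidt norm,
$$\|K_\bn\Gamma^{1/2}\|_2\leq\sum_i\|K_\bn M(\cO_i)^{1/2}\|\,\big(\tr\Gamma M(\cO_i)\big)^{1/2}\leq Ce^{-\omega N/2}.$$
There are at most $(N+1)^m$ outcomes, so the upper bound follows.

\emph{Lower bound.} Let $\cI(\mu)<\ii$, and let $F$ be the sum of the $K_\bn^*K_\bn$ over $|\bn/N-\mathbf h(\mu)|<\delta$. We have $0\leq F\leq1$, and $1-F$ is the sum over the other outcomes. By~\eqref{eq:main},
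\begin{align*}
\big(\tr\Gamma M(\cO)\big)^{1/2}&\leq\|F\Gamma^{1/2}\|_2+\|M(\cO)^{1/2}(1-F)\|\\
&\leq(\tr\Gamma F)^{1/2}+(N+1)^me^{-\omega N}.
\end{align*}
The left side is at least $e^{-N\cI(\mu)/2-o(N)}$. Taking $\omega>\cI(\mu)$, we obtain $\tr\Gamma F\geq e^{-N\cI(\mu)-o(N)}$. This proves Theorem~\ref{thm:dyn}.\qed

\section{Local equilibrium: proof of Theorem~\ref{thm:eq}}\label{sec:eq}

On the part of $\gF^{\otimes L}$ with $N$ particles in total, let
$$B=\sS_L\bigotimes_\ell P_{I_\ell},\qquad W=\bigotimes_\ell e^{-\sum_jw_\ell(p_j)},$$
where $\sS_L$ is the iterated product. Then $\|B\|\leq1$ and $\mathcal Z_NU\Gamma_NU^*=BWB^*$. We set $m_N(\cO)=\tr(M(\cO)BWB^*)$ and we prove, for every $\mu\in\cK$, that
\begin{equation}
\inf_{\cO\ni\mu}\limsup_{N\to\ii}\frac{\log m_N(\cO)}N\leq-\cF(\mu)\leq\inf_{\cO\ni\mu}\liminf_{N\to\ii}\frac{\log m_N(\cO)}N,
\label{eq:local}
\end{equation}
where $\cO$ is open. As $\cK$ is compact, this gives the lower semi-continuity of $\cF$, the limit of $N^{-1}\log\mathcal Z_N$ and the large deviation principle in $\cK$. Since $\cF$ is finite only on probability measures on $\R^2$, the theorem follows; see~\cite[Thm.~4.1.11 and Lem.~4.1.5]{DZ}.

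\subsection{Gluing the boxes}
Assume that $(\mu_1,\dots,\mu_L)\xrightarrow{B}\mu$ and that all the $\mu_\ell$ are tight. Each $P_{I_\ell}$ is a product of two operators of the kind considered in Proposition~\ref{prop:back}, so it leaves $\mu_\ell$ unchanged. By Theorem~\ref{thm:sc}, $\mu=\mu_1\star\dots\star\mu_L$, and $\mu_\ell$ is supported where
\begin{equation}
b_{\ell-1}-\tfrac12\phi*\bar\mu_\ell(\lambda)\leq y\leq b_\ell+\tfrac12\phi*\bar\mu_\ell(\lambda).
\label{eq:region}
\end{equation}
As in the proof of~\eqref{eq:split}, the sheared $\mu_\ell$ is the part of $\mu$ between the curves $Y_{b_{\ell-1}}$ and $Y_{b_\ell}$. Hence $\mu=\mu_\rho$, with $\rho$ of mass one supported in $[b_0,b_L]\times\R$, and $\mu_\ell=\mu_{\rho\1_{I_\ell}}$. In particular, the $\mu_\ell$ are determined by $\mu$.

Conversely, for every admissible $\rho$ of this kind, the measures $\mu_\ell=\mu_{\rho\1_{I_\ell}}$ have the product $\mu_\rho$. The change of variables $dy=2\pi\rho_s\,dx$ gives
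\begin{equation}
\cF(\mu_\rho)=\sum_\ell\iint\Big(w_\ell\,\mu_\ell-\frac{s(2\pi\mu_\ell)}{2\pi}\Big)\,dy\,d\lambda.
\label{eq:Fsum}
\end{equation}
The integrand is at least $-(2\pi)^{-1}\log(1+e^{-w_\ell})$, and it vanishes for $|y|>r_0:=\max_\ell|b_\ell|+1/c$. So $\cF$ is well defined and bounded from below.

\subsection{Upper bound}
Fix $\eta>0$ and put
$$w_\ell^\eta(\lambda)=\inf_{|\lambda'-\lambda|\leq\eta}w_\ell(\lambda')-\eta,\qquad g_\ell(y,\lambda)=e^{-w_\ell^\eta(\lambda)-(|y|-r_0)_+}.$$
Then $g_\ell\in L^1(\R^2)$, and $e^{-w_\ell(p)}\leq\Op(e^{-w_\ell^\eta})$ for large $N$.

For $z=(z^1,\dots,z^L)$ with $z^\ell\in\R^{2n_\ell}$, let $\psi_z=\bigotimes_\ell\sqrt{n_\ell!}\,\cA f_{z^\ell}$. Hadamard's inequality gives $\|\psi_z\|\leq1$. We denote by $dz$ the measure $\prod_\ell dz^\ell/(n_\ell!(2\pi\hbar)^{n_\ell})$, summed over $n_1+\dots+n_L=N$. Finally, let $G(z)=\prod_{\ell,j}g_\ell(z^\ell_j)$ and $D(z)=\sum_{\ell,j}(|y^\ell_j|-r_0)_+$. Then $\int G\,dz\leq e^{CN}$ and
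\begin{equation}
m_N(\cO)\leq\int G(z)\,e^{D(z)}\,\|M(\cO)^{1/2}B\psi_z\|^2\,dz.
\label{eq:upper}
\end{equation}

We have $\|P_I\Phi\|\leq\sqrt{n!}\,\|\1_{I^n}e^{i\vartheta_n(p)}\Phi\|$ for $n$-particle states, and $|\hbar\partial_j\vartheta_n|\leq1/c$. Expanding in coherent states and using~\eqref{eq:kernel} and the Gaussian decay of $f_{z'}$, we find
$$\|B\psi_z\|\leq N!\,C^Ne^{-\sqrt N\,D(z)/2}.$$
The region $D(z)\geq\eta N$ therefore contributes less than any exponential to~\eqref{eq:upper}. On its complement we bound $e^{D(z)}$ by $e^{\eta N}$.

Fix $\omega$ and a point $k=(\mu_1,\dots,\mu_L)\in\cK^L$. We estimate the contribution of the $z$ whose empirical measures are close to $k$.

Suppose first that $B$ separates $k$ from $\mu$. By Lemma~\ref{lem:kernel} with $\vartheta=0$, the vector $\psi_z$ is concentrated near its empirical measures, up to an error smaller than any exponential. For $z$ near $k$ and $\cO$ small we thus have $\|M(\cO)^{1/2}B\psi_z\|\leq2e^{-\omega N}$. The contribution is at most $e^{(C-2\omega)N}$.

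Suppose now that $k\xrightarrow{B}\mu$. We use $\|M(\cO)^{1/2}B\psi_z\|\leq\|\psi_z\|$. For continuous functions $u_\ell$ on $[-\ii,\ii]^2$,
$$\int G(z)\,e^{\sum_{\ell,j}u_\ell(z^\ell_j)}\|\psi_z\|^2\,dz\leq\prod_\ell\det\big(1+\Op(g_\ell e^{u_\ell})\big).$$
By~\eqref{eq:BL} and Chebyshev's inequality, a small neighborhood of $k$ contributes with an exponential rate at most $\eta-F_\eta(k)$, up to an arbitrarily small error, where
$$F_\eta(k)=\sum_\ell\sup_{u}\Big\{\int u\,d\mu_\ell-\frac1{2\pi}\int\log(1+g_\ell e^{u})\Big\}.$$
If some $\mu_\ell$ is not tight, we take $u$ large near infinity and find $F_\eta(k)=\ii$. Otherwise $k$ is the unique point described in the previous subsection. The supremum can then be extended to bounded measurable $u$ and computed pointwise. It equals~\eqref{eq:Fsum} with $w_\ell^\eta$ in place of $w_\ell$, which increases to $\cF(\mu)$ as $\eta\to0$.

We cover $\cK^L$ by finitely many of these neighborhoods, and we let $\omega\to\ii$ and $\eta\to0$. This proves the first inequality in~\eqref{eq:local}.

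\subsection{Lower bound}
Let $\mu=\mu_\rho$ with $\cF(\mu)<\ii$, and let $\cO$ be an open set containing $\mu$.

\subsubsection*{Step 1. Approximation}
We may assume that $\rho$ has compact support in $\bigcup_\ell I_\ell\times\R$ and that $\rho\leq(1-\eta_0)\rho_s$ for some $\eta_0>0$. Indeed, let $D_k$ be compact sets increasing to $\bigcup_\ell I_\ell\times\R$, and solve
$$\rho^k=\Big(1-\frac1k\Big)\1_{D_k}\,\frac\rho{\rho_s}\,\frac{1+\phi*\rho^k}{2\pi}$$
by a Neumann series. Then $\rho^k$ increases to a limit $\rho^\ii\leq\rho$. The difference $d=\rho-\rho^\ii$ satisfies $d\leq\phi*d/2\pi$, so it vanishes by~\eqref{eq:Poisson} below.

We restore the mass by a convex combination of $\rho^k$ with $(4\pi)^{-1}\1_D$, where $D\subset I_1\times\R$ is a fixed compact rectangle of area $8\pi$. The resulting densities have the required properties and converge to $\rho$ in $L^1$, so their images converge to $\mu$. The upper limit of their free energies is at most $\cF(\mu)$, by dominated convergence for the term $w\rho$ and by Fatou's lemma for the entropy.

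The measures $\mu_\ell=\mu_{\rho\1_{I_\ell}}$ are now bounded by $(1-\eta_0)/2\pi$, and they are compactly supported in the interior of the regions~\eqref{eq:region}. Since $B$ separates $(\mu_\ell)$ from every point of $\cO^c$, there is a neighborhood $\cO'$ of $(\mu_\ell)$ with
\begin{equation}
\|M(\cO^c)^{1/2}B\,M^{\otimes L}(\cO')^{1/2}\|\to0.
\label{eq:glue}
\end{equation}

\subsubsection*{Step 2. Trial states}
Let $0<\eta<\eta_0$ and $d_\hbar=\sqrt{2\pi\hbar}$. Choose a real $\zeta\in C^\ii_c(0,1+\eta)$ with $\sum_{l\in\mathbb Z}\zeta(\cdot+l)^2=1$. The wave packets given in momentum space by
$$d_\hbar^{-1/2}\,\zeta\big(\lambda/d_\hbar-(1+\eta)k\big)\,e^{-ild_\hbar\lambda/\hbar},\qquad k,l\in\mathbb Z,$$
are orthonormal. Their centers $(ld_\hbar,(1+\eta)kd_\hbar)$ form a lattice of density $N/(2\pi(1+\eta))$.

Divide the plane into squares $\alpha$ of side $\eps$. Fix integers $n_{\ell,\alpha}=N\mu_\ell(\alpha)+O(1)$ with sum $N$, which vanish when $\mu_\ell(\alpha)=0$. We consider all the vectors $\Phi=\bigotimes_\ell\Phi_\ell$, where $\Phi_\ell$ is a Slater determinant containing $n_{\ell,\alpha}$ packets centered in each $\alpha$. They form an orthonormal family. By Stirling's formula and the concavity of $s$, its cardinality is at least
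\begin{equation}
\exp\Big(N\sum_\ell\iint\frac{s(2\pi(1+\eta)\mu_\ell)}{2\pi(1+\eta)}-o(N)\Big).
\label{eq:count}
\end{equation}
The packets have compact support in $\lambda$, and $W$ is a function of the rapidities. Hence
\begin{equation}
W\geq\exp\Big(-N\sum_\ell\int w_\ell\,d\mu_\ell-N\,o_\eps(1)-o(N)\Big)\sum_\Phi|\Phi\rangle\langle\Phi|.
\label{eq:Wlow}
\end{equation}
Under the Husimi law of a Slater determinant, $\int g\,d\mu_z$ has variance at most $\|g\|_\ii^2/N$. For $\eps$ small it follows that $\|M^{\otimes L}(\cO')\Phi-\Phi\|\to0$, uniformly in $\Phi$. By~\eqref{eq:glue}, $\|M(\cO^c)^{1/2}B\Phi\|\to0$.

\subsubsection*{Step 3. All the particles are in their box}
We show that $\|B\Phi\|=\prod_\ell\|P_{I_\ell}\Phi_\ell\|\to1$. Let $\Phi_\ell$ have $n\geq1$ particles. We use $\vartheta_n=\vartheta_{n-1}+\vartheta_{n-1,1}$, the inclusion $C_n\subset C_{n-1}\times\R$ and the unitarity of $U$ for $n-1$ particles. This gives
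\begin{align*}
\|(1-P_{(-\ii,b_\ell)})\Phi_\ell\|&=\|\1(x_n>b_\ell)\1_{C_n}Z_n^*\Phi_\ell\|\\
&\leq\sqrt n\,\|\1(x_n>b_\ell)\,e^{i\vartheta_{n-1,1}(p)}\Phi_\ell\|.
\end{align*}
Fix $\lambda_1,\dots,\lambda_{n-1}$ in the momentum support of $\Phi_\ell$. In the last variable, $\Phi_\ell$ is a combination of the $n$ orthonormal packets. The phase $\hbar\vartheta_{n-1,1}$ has bounded derivatives of all orders in $\lambda_n$, and its first derivative is within $C\eps+o(1)$ of $\frac12\phi*\bar\mu_\ell(\lambda_n)$. For $\eps$ small, the centers of the packets stay at a fixed positive distance from the boundary of~\eqref{eq:region}. Integrating by parts in $\lambda_n$, we see that each packet, multiplied by $e^{i\vartheta_{n-1,1}}$, has a norm $O(N^{-\ii})$ on $\{x_n>b_\ell\}$. The right side above is therefore $O(N^{-\ii})$. The left endpoint is treated in the same way.

We conclude that $\|M(\cO)^{1/2}B\Phi\|\to1$, uniformly in $\Phi$. We insert~\eqref{eq:count} and~\eqref{eq:Wlow} in $m_N(\cO)$, and we let $\eps\to0$ and then $\eta\to0$. By~\eqref{eq:Fsum}, this gives the second inequality in~\eqref{eq:local} and ends the proof of Theorem~\ref{thm:eq}.\qed

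\appendix
\section{Proof of Lemma~\ref{lem:curves}}\label{app}

Call $\mathcal G_a(Y)$ the right side of~\eqref{eq:curve}. The map $\mathcal G_a$ preserves the order, its values lie within $1/c$ of $a$, and they are uniformly Lipschitz in $\lambda$. The iterates of the constant $a-1/c$ therefore increase to a limit. This limit is a solution, because $\mu$ does not charge graphs.

Let $Y$ and $Y'$ be two solutions. Then $Y-Y'=\phi*g$, where $g(\lambda)=\int_{Y'(\lambda)}^{Y(\lambda)}\mu(y,\lambda)\,dy$ is integrable. So $Y-Y'$ is continuous and tends to zero at infinity. The Pauli constraint~\eqref{eq:Pauli} gives
$$|Y-Y'|\leq\frac\phi{2\pi}*|Y-Y'|.$$
Since $\phi/2\pi$ is a positive probability density, evaluating at a maximum point shows that $Y=Y'$.

Let $(a_n,\mu_n)\to(a,\mu)$ in $\R\times\cB$. The corresponding solutions converge locally uniformly along a subsequence. As $\bar\mu$ is tight and $\mu$ does not charge the limiting graph, we can pass to the limit in~\eqref{eq:curve} and in the definition of $\nu_a^\pm$. By uniqueness, this proves continuity.

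For $d>0$ we have $\mathcal G_{a+d}(Y_a+d)\geq Y_a+d$, hence $Y_{a+d}\geq Y_a+d$ by iteration. It follows that $(a,\lambda)\mapsto(Y_a(\lambda),\lambda)$ is a homeomorphism of $\R^2$, which fixes $y=\pm\ii$. The inverse image $\rho$ of $\mu$ under this map is determined by $\bar\mu$ and the $\nu_a^-$. So is the map itself, since $Y_a=a+\frac12\phi*(\nu_a^--\nu_a^+)$. Thus $\mu$ is determined by these data.

Assume now that $\mu$ is tight. Then $\rho$ is a measure on $\R^2$ and $Y_a(\lambda)=Y_\rho(a,\lambda)$. For an interval $I=(a,a')$ we have $Y_{a'}-Y_a=|I|+\phi*\rho(I,\cdot)$, so that~\eqref{eq:Pauli} gives
$$\rho(I,\cdot)\leq\frac{|I|+\phi*\rho(I,\cdot)}{2\pi}\,d\lambda.$$
This extends to all Borel sets $I$. The function $\phi/2\pi$ is the Poisson kernel of width $c$, and its $k$-th convolution power is the Poisson kernel of width $kc$. Therefore, for a finite positive measure $\nu$,
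\begin{equation}
\nu\leq\frac{\phi*\nu}{2\pi}\quad\Longrightarrow\quad\nu\leq\frac{\nu(\R)}{\pi kc}\,d\lambda\ \text{ for all }k\quad\Longrightarrow\quad\nu=0.
\label{eq:Poisson}
\end{equation}
Hence $\rho(I,\cdot)=0$ when $|I|=0$. It follows that $\rho$ has a density, that it is admissible, and that $\mu=\mu_\rho$.

Conversely, let $\rho$ be admissible. Then $\partial_xY_\rho=2\pi\rho_s$, so $\mu_\rho(Y_\rho,\lambda)=\rho/(2\pi\rho_s)\leq1/2\pi$. The function $Y_\rho(a,\cdot)$ solves~\eqref{eq:curve} for $\mu_\rho$. By uniqueness, the two constructions are inverse to each other.\qed

\end{document}
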